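# Discrete Schrödinger Bridges Condense at Every Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two independent samples of $N$ points in $\mathbb R^d$ are matched at random, with Gibbs weights given by the total squared distance at temperature $\varepsilon$. This is the discrete Schrödinger bridge of Harchaoui, Liu and Pal, who studied it for fixed $\varepsilon$. We study it at the scale $\varepsilon=\beta N^{-2/d}$, where each point has a bounded number of likely partners. For every $d\ge3$ and every $\beta>0$, two independent draws of the matching differ by cycles of length of order $N$, and the normalized cycle lengths converge to the Poisson–Dirichlet law $\mathrm{PD}(1)$. We also prove that the Gibbs measure is replica symmetric for every $\beta>0$. At zero temperature, differences of empirical Kantorovich potentials are unique up to the cost of a single matched pair. The proofs rest on an infrared bound obtained from the Hoeffding decomposition of the free energy and the Alexandrov–Fenchel inequality. They use neither reflection positivity nor a small parameter.

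## 1. Introduction

Let $X_1,\dots,X_N$ and $Y_1,\dots,Y_N$ be independent samples from two distributions $P$ and $Q$ on $\mathbb R^d$. Given the samples and a temperature $\varepsilon>0$, put

$$q(\sigma)\propto\exp\Big(-\frac1\varepsilon\sum_{i=1}^N|X_i-Y_{\sigma(i)}|^2\Big),\qquad \sigma\in\mathcal S_N. \tag{1}$$

The average of the matchings under $q$ is the discrete Schrödinger bridge [17]. For fixed $\varepsilon$, each point chooses among order $N$ partners. At $\varepsilon=0$ one recovers the optimal matching. For $d\ge3$ these regimes meet at $\varepsilon\asymp N^{-2/d}$, where (1) is a disordered model with short-range interactions.

Draw $\sigma$ and $\tau$ independently from $q$. The cycles of $\pi=\tau^{-1}\sigma$ are the groups of points that must trade partners together to turn one matching into the other. One might expect them to be short when $\varepsilon N^{2/d}$ is a small constant. We show that for $d\ge3$ this never happens. Some cycles always have length of order $N$, and they divide their total length as the cycles of a uniform permutation do.

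**Schrödinger bridges and permanents.** For fixed $\varepsilon$, Harchaoui, Liu and Pal [17] used the Hoeffding decomposition to find the fluctuations of the bridge and the limit law of its partition function, which is a permanent. Their conjecture on the Sinkhorn plan was proved in [15]. Tripathi [27] obtained exact asymptotics of the partition function for deterministic points. These works concern fixed $\varepsilon$.

**Feynman cycles.** As recalled in [17], the weights (1) with $Y_i=X_i$ go back to Feynman [11], who related long cycles to Bose–Einstein condensation. When the positions are integrated out, macroscopic cycles and their Poisson–Dirichlet law follow from exact formulas [3, 7]. For fixed lattice points, cycles are finite at small $\varepsilon$ [13]. For larger $\varepsilon$, the law $\mathrm{PD}(1)$ was conjectured and tested numerically in [16]. The same law appears for random transpositions [24] and Mallows permutations [14]. Infinite cycles for the interchange process in $d\ge5$ were obtained in [8].

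**Dimer models.** The pair $(\sigma,\tau)$ is a double-dimer configuration. Long-range order and macroscopic loops on tori of dimension $d\ge3$ were proved by Taggi [26] and by Quitmann and Taggi [23], and for more general translation-invariant weights by Klippel, Taggi and Wu [19]. Their proofs use reflection positivity [12], which a random sample lacks. Peres and Sly [22] studied a planted relative of (1), the randomly perturbed lattice. That model does have a rigid phase at small noise.

**Random Euclidean matching.** Much is known about the optimal cost [1, 4], recently including its one-sample fluctuations [10]. Mézard and Parisi [21] analyzed Euclidean matching by the replica method. We know of no earlier proof of replica symmetry, or of macroscopic cycles, for (1) at the scale $\varepsilon\asymp N^{-2/d}$.

### 1.1 Main results

**Assumption 1.** For some $\lambda\ge1$, the law $P$ has a Hölder continuous density on $\Omega=[0,1]^d$ with values in $[\lambda^{-1},\lambda]$. The law $Q$ is the image of $P$ under $T=\nabla\varphi$, where $\varphi\in C^2(\mathbb R^d)$ and $\lambda^{-1}I\preceq\nabla^2\varphi\preceq\lambda I$.

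This is assumed throughout, and it allows $P=Q$. Let $r_N$ equal $1/N$ for $d=1$, $(\log N)/N$ for $d=2$, and $N^{-2/d}$ for $d\ge3$. We write $\mathbb E_q$ for expectation over the matchings given the samples, and $\mathbb E$ for the full expectation.

Let $\Pi_{ij}$ be the probability, given the samples, that $i$ and $j$ lie on the same cycle of $\pi$. Let $v=(|\mathcal C|/N)_{\mathcal C}$ be the vector of normalized cycle lengths, and $v^\downarrow$ its decreasing rearrangement. Define the *condensate fraction* $m_N>0$, a function of the samples, by

$$m_N^2=2\,\mathbb E_q\|v\|_2^2=\frac2{N^2}\sum_{i,j}\Pi_{ij}.$$

**Long-range order.** The first result is non-asymptotic.

**Theorem 1.** *For all $d\ge1$, $N\ge2$ and $\varepsilon>0$, we have $\Pi_{12}\le1/2$ and*

$$\mathbb E\log\frac1{2\Pi_{12}}\le C\Big(\frac{r_N}\varepsilon+\sqrt{\frac{r_N}\varepsilon}\Big),$$

*where $C$ depends only on $P$ and $\lambda$. The same bound holds for $\mathbb E\log(1/m_N^2)$.*

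**Replica symmetry.** Although distant points share a cycle with positive probability, their partners are asymptotically independent.

**Theorem 2.** *Let $d\ge3$ and $\varepsilon=\beta N^{-2/d}$, with $\beta>0$ arbitrary. Then*

$$\max_{s\in[-1,1]^{N\times N}}\ \frac1N\,\mathbb E_q\Big|\sum_i\big(s_{i\sigma(i)}-s_{i\tau(i)}\big)\Big|\to0\quad\text{in probability}. \tag{2}$$

*Moreover, the total variation distance between the $q$-law of $(\sigma(1),\sigma(2))$ and the product of its marginals tends to zero in probability.*

Taking $s$ to be the matrix of a third draw shows that the overlap $N^{-1}\#\{i:\sigma(i)=\tau(i)\}$ has vanishing variance given the samples.

**The limit law.** Let $V$ have law $\mathrm{PD}(1)$, the limit law of the ordered, normalized cycle lengths of a uniform permutation [2]. Let $\mathcal W$ be the Wasserstein-1 distance between laws on $\ell^2$. Our main result is the following.

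**Theorem 3.** *Let $d\ge3$ and $\varepsilon=\beta N^{-2/d}$, with $\beta>0$ arbitrary. Then $1/m_N$ is tight, and*

$$\mathcal W\big(\mathrm{Law}(v^\downarrow\mid X,Y),\ \mathrm{Law}(m_NV\mid X,Y)\big)\to0\quad\text{in probability}, \tag{3}$$

*where $V$ is independent of the samples. In particular, $v^\downarrow/m_N$ converges in law to $\mathrm{PD}(1)$, and*

$$\lim_{\delta\downarrow0}\ \liminf_{N\to\infty}\ \mathbb P(\pi\text{ has a cycle of length at least }\delta N)=1.$$

**Other temperatures.** The next statement shows that $N^{-2/d}$ is the exact threshold scale when $d\ge3$.

**Proposition 4.** *Let $d\ge1$.*

*(a) If $\varepsilon/r_N\to\infty$, then $m_N\to1$ in probability and (3) holds.*

*(b) For all $N$ and $\varepsilon$, $\ \mathbb P(\sigma(1)\ne\tau(1))\le C(\varepsilon N^{2/d})^{d/(d+2)}$.*

Theorem 1 also has a zero-temperature form. Let $\mathrm{cost}(\sigma)=\sum_i|X_i-Y_{\sigma(i)}|^2$, with minimum $\mathrm{OPT}$. A *Kantorovich pair* is a pair $a,b\in\mathbb R^N$ with $a_i+b_j\le|X_i-Y_j|^2$ for all $i,j$ and $\sum_i(a_i+b_i)=\mathrm{OPT}$.

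**Corollary 5.** *Let $G$ be the minimum of $\mathrm{cost}(\sigma)+\mathrm{cost}(\tau)-2\,\mathrm{OPT}$ over the pairs for which $1$ and $2$ lie on one cycle of $\tau^{-1}\sigma$. Then $\mathbb EG\le Cr_N$. The values of $a_1-a_2$ over all Kantorovich pairs lie in an interval of length at most $G$.*

Here $r_N$ is the order of the cost of one matched pair when $P=Q$, while $X_1$ and $X_2$ are at distance of order one.

*Remark.* We do not prove that $m_N$ converges to a constant for fixed $\beta$. For $d\le2$ we do not determine the cycle structure when $N^{-2/d}\lesssim\varepsilon\lesssim r_N$.

### 1.2 Outline of the paper

Section 2 shows that $\log(1/2\Pi_{12})$ is a squared Hilbert distance between $X_1$ and $X_2$. Its mean is governed by the second Hoeffding component of the free energy, which we control by Bessel's inequality. This gives Theorem 1 and an infrared bound. Section 3 proves Theorem 2 by reconnecting long cycles where they pass close to each other. Section 4 deduces that distant modifications of the sample do not interact, and then proves Theorem 3 by making a few rows of the matrix identical.

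## 2. Long-Range Order and the Infrared Bound

### 2.1 Permanents and pictures

Put $\tilde c(x,y)=2(\varphi(x)+\varphi^*(y)-x\cdot y)$ and $K(x,y)=e^{-\tilde c(x,y)/\varepsilon}$, where $\varphi^*$ is the convex conjugate of $\varphi$. Then

$$\lambda^{-1}|y-T(x)|^2\le\tilde c(x,y)\le\lambda|y-T(x)|^2 .$$

Any positive matrix defines a Gibbs measure on matchings, which is unchanged by rescaling rows and columns. The matrix $K=(K(X_i,Y_j))$ therefore defines (1). We identify a point $x$ with the row $(K(x,Y_j))_j$.

For a fixed $p$, call $X_{p+1},\dots,X_N$ and all the $Y_j$ the *bulk*. Let $Z(u_1,\dots,u_p)$ be the permanent of $K$ with its first $p$ rows replaced by $u_1,\dots,u_p$, and let $F=\log Z$. When these rows are points,

$$\nabla_{x_i}F=\frac2\varepsilon\,\mathbb E_q\xi_i,\qquad\text{and}\qquad F+\frac2\varepsilon\sum_{i\le p}\varphi(x_i)\ \text{ is convex}. \tag{4}$$

Here $\xi_i=Y_{\sigma(i)}-T(x_i)$ is the *displacement* of row $i$. Convexity holds because the function is a log-Laplace transform.

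Give each row two *slots* $e,\bar e$. A *picture* $\omega$ assigns a column to each slot, using every column twice. It is a 2-regular bipartite multigraph, whose components we call *loops*. Let $n(\omega)$ be the number of loops and $w(\omega)$ the product of the $2N$ matrix entries used. Put

$$\mu(\omega)=\frac{2^{n(\omega)}w(\omega)}{2^N(\operatorname{per}K)^2}.$$

Superpose a red matching $\sigma$ and a blue matching $\tau$, choosing the red slot of each row by a fair coin. Each loop has two admissible colorings, so the resulting picture has law $\mu$. Its loops are the cycles of $\pi$.

For disjoint sets $I,J$ of $k$ rows each, let $K^{I,J}$ be the matrix in which the rows $J$ are replaced by copies of the rows $I$. Superpose independent Gibbs matchings of $K^{I,J}$ (red) and $K^{J,I}$ (blue), so that rows in $I$ have two red slots and rows in $J$ have two blue slots. Call the law of this picture $\mu_{I,J}$. The following is a form of the classical switching identity for dimers; see [18, 23].

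**Lemma 6.** *Let $n'(\omega)$ be the number of loops meeting $I\cup J$. For every positive matrix $K$,*

$$\frac{d\mu_{I,J}}{d\mu}=\frac{4^k(\operatorname{per}K)^2}{\operatorname{per}K^{I,J}\operatorname{per}K^{J,I}}\ 2^{-n'}\ \mathbf 1\{I\text{ and }J\text{ alternate along each loop}\}.$$

*Given the picture, the loops avoiding $I\cup J$ are colored independently and uniformly. In particular, if the first two rows are $u_1,u_2$, then*

$$2\Pi_{12}=\frac{Z(u_1,u_1)Z(u_2,u_2)}{Z(u_1,u_2)^2}. \tag{5}$$

*Proof.* Every column receives both colors. Travel along a loop and record the color of the slot by which each row is left. It changes from red to blue at rows of $J$, from blue to red at rows of $I$, and nowhere else. A loop meeting $I\cup J$ thus has one admissible coloring if $I$ and $J$ alternate on it, and none otherwise. Every other loop has two. The total weight of the colored pictures is $2^{N-2k}\operatorname{per}K^{I,J}\operatorname{per}K^{J,I}$, which gives the density. Integrating it for $k=1$ gives (5). ∎

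We use the Alexandrov–Fenchel inequality for permanents [20]. If the other $N-2$ rows and $u$ are positive, and $u'$ is any real vector, then

$$Z(u,u')^2\ge Z(u,u)Z(u',u'). \tag{6}$$

The next lemma is a version of the fact that $\log\cosh$ of hyperbolic distance is of negative type [9].

**Lemma 7.** *Fix $N-2$ positive rows, called the background. There is a continuous map $\Phi$ from $\mathbb R^d$ to a Hilbert space, and a function $l$, such that*

$$F(x,x')=l(x)+l(x')-\langle\Phi(x),\Phi(x')\rangle .$$

*Consequently $\log(1/2\Pi_{12})=\|\Phi(X_1)-\Phi(X_2)\|^2$.*

*Proof.* Fix $x_0$, and put $e^{l(x)}=Z(x,x_0)/Z(x_0,x_0)^{1/2}$ and $S(x,x')=1-Z(x,x')e^{-l(x)-l(x')}$. Apply (6) with $u=x_0$ and $u'=\sum_i t_ie^{-l(x_i)}K(x_i,\cdot)$. It shows that $S$ is positive semidefinite. Since $S(x,x)<1$, we have $|S|<1$. By Schur's product theorem, $-\log(1-S)=\sum_{n\ge1}S^n/n$ is positive semidefinite, so it is a Gram kernel. The last claim follows from (5). ∎

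### 2.2 The Hoeffding bound

**Lemma 8.** *We have $\Delta^2:=\mathbb E|\xi_1|^2\le C(\varepsilon+r_N)$.*

*Proof.* We may assume $\varepsilon\le1$. Write $Z_\varepsilon=\operatorname{per}K$. By Jensen's inequality,

$$\frac1{2\varepsilon}\,\mathbb E_q\sum_i\tilde c(X_i,Y_{\sigma(i)})\le\log Z_{2\varepsilon}-\log Z_\varepsilon .$$

A permanent is at most the product of its row sums, and $Q$ has a bounded density. Hence $\mathbb E\log Z_{2\varepsilon}\le N\log(CN\varepsilon^{d/2})$.

The points $T^{-1}(Y_j)$ are an i.i.d. sample from $P$. Under Assumption 1, the optimal matching of two such samples has expected total squared length at most $CNr_N$ [6, Theorem 1.1]. Divide $\Omega$ into $n\le C\varepsilon^{-d/2}$ cubes of side at most $\sqrt\varepsilon$, and permute the rows of that matching within each cube. This gives at least $(N/en)^N$ matchings, by $j!\ge(j/e)^j$ and convexity. Therefore

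$$\mathbb E\log Z_\varepsilon\ge N\log(N\varepsilon^{d/2}/C)-CN(1+r_N/\varepsilon).$$

Exchangeability of the rows completes the proof. ∎

Let $h$ be the largest power of two not exceeding $N^{-1/d}$. Dyadic cubes of side $h$ are called *cells*. Let $B_\ell(x)$ be the dyadic cube of side $\ell$ containing $x$. Write $\bar\Phi$ and $\bar\Phi_B$ for the $P$-averages of $\Phi$ over $\Omega$ and over a cube $B$.

**Proposition 9.** *Let the background be $X_3,\dots,X_N$. Then*

$$\mathbb E\|\Phi(X_1)-\bar\Phi\|^2\le C\big(r_N/\varepsilon+\sqrt{r_N/\varepsilon}\,\big). \tag{7}$$

*If $d\ge3$ and $\varepsilon=\beta N^{-2/d}$, then for every power of two $R\in[1,1/h]$,*

$$\mathbb E\|\bar\Phi_{B_{Rh}(X_1)}-\bar\Phi\|^2\le C_\beta R^{1-d/2}. \tag{8}$$

*Proof.* Put $f(x,x')=\mathbb EF(x,x')$, $f_1(x)=\int f(x,x')\,dP(x')$ and $f_2(x,x')=f(x,x')-f_1(x)$.

*Step 1. Bessel's inequality.* Given $X_1$, the first order Hoeffding projections of $\nabla_{x_1}F$ on $X_2,\dots,X_N$ are orthogonal. They equal $\nabla_xf_2(X_1,X_j)$. By (4),

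$$\iint|\nabla_xf_2|^2\,dP\,dP\le\frac{4\Delta^2}{(N-1)\varepsilon^2},\qquad\int|\nabla f_1|\,dP\le\frac{2\Delta}\varepsilon. \tag{9}$$

*Step 2. Scales above $h$.* Let $J(\ell)$ be the $P$-average of $f_2(\cdot,x')$ over $B_\ell(x')$, integrated against $dP(x')$. Let $J(0)=\int f_2(x,x)\,dP(x)$. By Lemma 7,

$$-J(\ell)=\mathbb E\|\bar\Phi_{B_\ell(X_1)}-\bar\Phi\|^2,\qquad -J(0)=\mathbb E\|\Phi(X_1)-\bar\Phi\|^2 .$$

We have $J(1)=0$. The $L^1$ Poincaré inequality on successive dyadic cubes gives

$$|J(\ell)|\le C\iint|\nabla_xf_2(x,x')|\,k_\ell(x,x')\,dx\,dx',\qquad k_\ell(x,x')=\sum_{\ell\le\ell'\le1}(\ell')^{1-d}\,\mathbf 1\{x\in B_{\ell'}(x')\},$$

where $\ell'$ is dyadic. The squared $L^2$ norm of $k_\ell$ is at most $C$ for $d=1$, $C\log(2/\ell)$ for $d=2$, and $C\ell^{2-d}$ for $d\ge3$. Cauchy–Schwarz, (9) and Lemma 8 yield (8). They also yield $|J(h)|\le C\sqrt{r_N}\,\Delta/\varepsilon$ in every dimension.

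*Step 3. Scales below $h$.* Let $g$ be convex on a cell $B$, and let $x'\in B$. Average the inequality $g(x')\ge2g(\frac{x+x'}2)-g(x)$ over $x\in B$ and use the Poincaré inequality. This shows that $g(x')$ is at least the $P$-average of $g$ over $B$, minus $Ch^{1-d}\int_B|\nabla g|$. By (4), we may take $g=f(\cdot,x')+\lambda|\cdot-x'|^2/\varepsilon$. The term $f_1$ cancels in $J(0)-J(h)$, so

$$J(0)-J(h)\ge-C\iint|\nabla_xf_2|\,k_h-Ch\int|\nabla f_1|\,dP-\frac{Ch^2}\varepsilon .$$

Since $h^2\le Cr_N$, (9) and Lemma 8 give (7). ∎

*Proof of Theorem 1.* Combine Lemma 7 with (7). The bound for $m_N$ follows from Jensen's inequality. ∎

*Proof of Corollary 5.* As $\varepsilon\to0$, $\varepsilon\log(1/2\Pi_{12})\to G$, so Fatou's lemma gives $\mathbb EG\le Cr_N$. By (5), $G=\mathrm{OPT}_{11}+\mathrm{OPT}_{22}-2\,\mathrm{OPT}$, where $\mathrm{OPT}_{ii}$ is the optimal cost with both of the first two points at $X_i$. Weak duality gives $\mathrm{OPT}-\mathrm{OPT}_{22}\le a_1-a_2\le\mathrm{OPT}_{11}-\mathrm{OPT}$. ∎

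For a set of $k$ rows, let $\chi=(\chi_{\mathcal C})$ list the fractions of these rows lying on each cycle. Suppose that $q$ is invariant under permutations of these rows. Then the first-return map of $\pi$ on them is uniform, and so

$$\mathbb E_q\|\chi\|_2^2=\frac12+\frac1{2k},\qquad \chi^\downarrow\overset d=V_k . \tag{10}$$

Here $V_k$ is the vector of ordered, normalized cycle lengths of a uniform permutation of $k$ points. It converges in law to $V$.

*Proof of Proposition 4.* (a) Theorem 1 gives $m_N\to1$. Choose a dyadic $\ell$ with $N^{-1/d}\ll\ell\ll\min(1,\sqrt\varepsilon)$. Pick a dyadic cube of side $\ell$ with probability proportional to its number of rows, and pick $k$ independent uniform rows in it. Each is uniform on $\{1,\dots,N\}$, and they are distinct with probability tending to one.

Permuting them changes $\log q(\sigma)$ by at most $C\ell\sum_i(|\xi_i|+\ell)/\varepsilon$, the sum being over the chosen rows. This tends to zero in probability by Lemma 8, so (10) holds asymptotically. The mean of $\chi$ given $\pi$ and the samples is $v$. Hence $\mathbb E\|\chi-v\|_2^2=\mathbb E\|\chi\|_2^2-\mathbb E\|v\|_2^2\to1/2k$. Now let $k\to\infty$.

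(b) We have $\mathbb E_q|Y_{\sigma(1)}-Y_{\tau(1)}|^2=\varepsilon\operatorname{div}_{x_1}\mathbb E_qY_{\sigma(1)}$. By the divergence theorem, its expectation is at most $C\varepsilon$. The expected fraction of columns having another column within distance $t$ is at most $CNt^d$. Thus $\mathbb P(\sigma(1)\ne\tau(1))\le C\varepsilon/t^2+CNt^d$. Take $t^{d+2}=\varepsilon/N$. ∎

## 3. Contiguity and Replica Symmetry

From now on $d\ge3$ and $\varepsilon=\beta N^{-2/d}$, and constants may depend on $\beta$. Thus $\varepsilon\asymp h^2$ and $\Delta\le Ch$. We say that $\nu_N$ is *contiguous* to $\nu_N'$ if for each $\delta>0$ there is $\eta>0$ such that $\limsup\nu_N'(E_N)\le\eta$ implies $\limsup\nu_N(E_N)\le\delta$.

### 3.1 Moving finitely many rows

Let $Q_\rho(c)$ be the cube of half-side $\rho h$ centered at $c$. Fix $p$ and $\rho$, and draw finitely many *centers* from $P$, independently of each other and of the bulk. A *placement* puts each of the first $p$ rows at a point of $Q_\rho(c)$, for a prescribed center $c$. The prescription is the *type* of the placement, and the points may coincide. In a *random placement*, the points are independent and uniform in their cubes. We ignore the event, of vanishing probability, that fixed enlargements of these cubes overlap or leave $\Omega$.

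**Lemma 10.**

*(a) On events invariant under relabeling the rows, the law of the centers and a randomly placed system is contiguous to the law of an i.i.d. system with independent centers. Its density is bounded below when every cube contains at least $p$ rows.*

*(b) The supremum of $h|\nabla F|$ over all placements is tight.*

*(c) If $q,q'$ are the Gibbs measures of two placements of the same type, then $\mathbb E_q(dq'/dq)^4$ is tight, uniformly over the placements.*

*(d) Let the background of $\Phi$ consist of the bulk and $p-2$ placed rows. Then $\|\Phi(x)-\Phi(x')\|$ is tight, uniformly over the placement and over $x,x'$ in the cubes.*

*Proof.* (a) The density of the labeled system is of order $N^p$ when each of the first $p$ rows is in its cube, and is zero otherwise. Average it over relabelings. The result has the stated lower bound. It is at most $C(1+N')^p$, where $N'$ is the number of rows in the cubes, and this is bounded in every $L^t$. The same argument applies to a background of $N-2$ rows.

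(b) Take a random placement of radius $2\rho$. The density bound, Cauchy–Schwarz and Lemma 8 give $\mathbb E\sum_{i\le p}|\xi_i|\le Ch$. By (4), the mean of $h|\nabla F|$ over all placements of that type and radius has bounded expectation. Adding $\lambda\varepsilon^{-1}\sum_i|x_i-c_i|^2$, where $c_i$ is the center of row $i$, makes $F$ convex. The gradient of a convex function on the concentric half of a cube is bounded by a constant times its mean modulus on the whole cube. This proves (b).

(c) For placements $A,A'$, the logarithm of this moment is $F(A+4(A'-A))-4F(A')+3F(A)+O(1)$. The error comes from second differences of $\varphi/\varepsilon$. Apply (b) with radius $9\rho$.

(d) The squared norm is $2F(x,x')-F(x,x)-F(x',x')$. By (b), it suffices to prove tightness when all positions are random. By (a), we may then take the background to be i.i.d. and independent of $x,x'$. Now apply (7). ∎

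### 3.2 Proof of Theorem 2

If (2) failed, the summands would have a drift along long loops. Where two long strands pass close to each other, they can be reconnected in either direction, and this rules out a drift. The idea is related to cluster swapping [25] and chain swapping [5]. The main point is to produce two strands, which we do by forcing them and using Theorem 1 to bound the price.

Let $c\sim P$, let $U$ be the set of rows in $Q_S(c)$, and put

$$\Gamma_S=S^{-d}\max_s\ \mathbb E_q\Big|\sum_{i\in U}(s_{i\sigma(i)}-s_{i\tau(i)})\Big| .$$

Integrating over the position of the cube bounds the expectation of the left side of (2) by $C\,\mathbb E\Gamma_S+o(1)$, for each fixed $S$. It therefore suffices to prove

$$\lim_{S\to\infty}\limsup_{N\to\infty}\mathbb E\Gamma_S=0, \tag{11}$$

and we may pass to a subsequence in $N$.

*Step 1. Contacts suppress the drift.* In this step the points, the set $U$, and an array $s$ with $|s|\le1$ vanishing outside the rows of $U$ are arbitrary and fixed.

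Given a picture and a slot $e$, let $e'$ be the other slot using the same column, and put $\theta e=\overline{e'}$. The permutation $\theta$ advances one *step* along a loop, and $\theta^j\bar e=\overline{\theta^{-j}e}$. Let $s(e)$ be the entry of $s$ used by $e$. Define

$$a(e)=s(e)-s(\bar e),\qquad D_t(e)=\frac1t\sum_{j=1}^ta(\theta^je).$$

Then $D_t(e)+D_t(\bar e)=t^{-1}\sum_{j\le t}\big(a(\theta^je)-a(\theta^{-j}e)\big)$. On the eigenspace of $\theta$ with eigenvalue $e^{i\vartheta}$, $|\vartheta|\le\pi$, this operator has modulus at most $C\min(t|\vartheta|,1/(t|\vartheta|))$. Consequently

$$\sum_{t=2,4,8,\dots}\ \sum_e\big(D_t(e)+D_t(\bar e)\big)^2\le C|U|. \tag{12}$$

Call two rows *$t$-separated* if their loops have more than $t$ rows and neither can be reached from the other within $t$ steps, in either direction. Call a row $i$ *$r$-good* if:

- at most $r^{d+1}$ rows lie within distance $rh$ of it;
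- two of these rows, $i'$ and $i''$, are $\sqrt N$-separated;
- all slots of $i,i',i''$ have displacement at most $rh$.

Fix $M$, and call a loop *long* if it has more than $2^M$ rows. For large $N$, a good row $i$ on a long loop is $2^M$-separated from one of $i',i''$. Let $e,\bar e$ be the slots of $i$, and let $g$ be a slot of that other row.

Let $t\le2^M$. By separation, exchanging the columns of $e$ and $g$ changes $D_t(e)+D_t(\bar e)$ into $D_t(g)+D_t(\bar e)$. Exchanging those of $\bar e$ and $g$ changes it into $D_t(e)+D_t(g)$. These three sums determine $D_t(e)$:

$$2D_t(e)=[D_t(e)+D_t(\bar e)]+[D_t(e)+D_t(g)]-[D_t(g)+D_t(\bar e)].$$

Each exchange is an involution on pictures. It changes the number of loops by at most one, and here it changes the weight by a factor bounded in terms of $r$. There are at most $2r^{d+1}$ candidates for $g$. Changing variables gives

$$\mathbb E_\mu\big[D_t(e)^2;\ i\text{ is good and on a long loop}\big]\le C_r\,\mathbb E_\mu\big(D_t(e)+D_t(\bar e)\big)^2 .$$

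Let $D$ be the average of $D_t$ over $t=2,4,\dots,2^M$. Let $\Sigma_1$ be the sum of $|D(e)|$ over the slots of good rows of $U$ on long loops. By (12) and Cauchy–Schwarz,

$$\mathbb E_\mu\Sigma_1\le C_r|U|/\sqrt M. \tag{13}$$

*Step 2. One pair of strands makes most rows good.* Consider the i.i.d. system with a picture drawn from $\mu$, and independent centers $c,c'$. Call a cell a *fork* if it and its $3^d-1$ neighbors together contain two $\sqrt N$-separated rows.

Seen from a uniform cell, the indicator field of forks converges along a subsequence to a stationary field on $\mathbb Z^d$. We work along this subsequence. By the ergodic theorem, the density of sites with no fork within distance $r_0$ is the conditional probability of that event at the origin, given the invariant $\sigma$-field. As $r_0\to\infty$, it decreases to the indicator that there is no fork at all. In particular, it decreases to zero when the origin is a fork.

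Let $\Sigma_2$ be the number of rows of $U$ that are not $r$-good. We claim that

$$\lim_{r\to\infty}\limsup_{S\to\infty}\limsup_{N\to\infty}S^{-d}\,\mathbb E[\Sigma_2;\ \text{the cell of }c\text{ is a fork}]=0. \tag{14}$$

Cell counts have bounded second moments. By Cauchy–Schwarz, the rows with no fork within $r_0$ cells thus contribute an amount that vanishes as $r_0\to\infty$. For $r\ge Cr_0$, any other bad row either has more than $r^{d+1}$ rows within distance $rh$, or is within distance $Cr_0h$ of a row with displacement exceeding $rh$. By Markov's inequality and Lemma 8, these contribute at most $C_{r_0}/r$. This proves (14).

We record two more estimates for this system. Let $\Sigma_3$ count the slots of rows in $U$ whose next step leaves $U$. A step has mean length at most $Ch$, and $c$ is independent of the picture. Hence

$$\mathbb E\Sigma_3\le CS^{d-1}. \tag{15}$$

At most $3N^{3/2}$ ordered pairs of rows are within $\sqrt N$ steps of each other. Hence

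$$\mathbb P\big(\text{a row of }Q_1(c)\text{ is within }\sqrt N\text{ steps of a row of }Q_1(c')\big)\le C/\sqrt N. \tag{16}$$

*Step 3. Forcing two strands.* Take $p=4$. Let $A_j$ be the placement with the first $j$ rows at $c$ and the other $4-j$ rows at $c'$. Each second difference of $j\mapsto F(A_j)$ has the form $-\|\Phi(c)-\Phi(c')\|^2$, and is tight by Lemma 10(d). It follows that $Z(A_2)^2/(Z(A_0)Z(A_4))$ is tight.

Let $\nu$ be the law of the picture formed by independent Gibbs matchings $\sigma$ of $A_4$ and $\tau$ of $A_0$. By Lemma 6 with $I=\{1,2\}$ and $J=\{3,4\}$, the law $\nu$ is contiguous to the law $\mu$ of $A_2$. Let $A_2'$ be a random placement of the same type as $A_2$, with radius 1. By Lemma 10(c), $\nu$ is contiguous to the law $\mu$ of $A_2'$. These statements hold jointly with all the positions. We use the positions in $A_2'$ to define forks and good rows.

Call a quantity *negligible* if it tends to zero in probability when $N$, $S$, $M$ and $r$ tend to infinity, in that order. Remove the four placed rows from $U$, which affects the counts above by $O(1)$. Let $s$ be any array as in Step 1. It may depend on all the positions, but not on the matchings.

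By Lemma 10(a), the event in (16) has vanishing probability under $\nu$. Under $\nu$, a walk from row 1 or 2 meets $J$ before it next meets $I$. So, with probability tending to one, rows 1 and 2 are $\sqrt N$-separated and the cell of $c$ is a fork. By (13)–(15) and contiguity, $S^{-d}(\Sigma_1+\Sigma_2+2^M\Sigma_3)$ is negligible under $\nu$.

Now $\sum_{i\in U}(s_{i\sigma(i)}-s_{i\tau(i)})$ is the sum of $a(e)$ over the red slots of $U$. Let $\mathcal L$ be the set of these slots that lie on long loops. The map $\theta$ sends all but at most $\Sigma_3$ elements of $\mathcal L$ into $\mathcal L$. Therefore

$$\Big|\sum_{e\in\mathcal L}a(e)\Big|\le\Big|\sum_{e\in\mathcal L}D(e)\Big|+C2^M\Sigma_3\le\Sigma_1+2\Sigma_2+C2^M\Sigma_3 .$$

Recoloring a short loop reverses the sign of its contribution. All but at most four short loops are colored independently given the picture, so their total has second moment at most $C2^M|U|+C4^M$. We conclude that

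$$S^{-d}\sum_{i\in U}(s_{i\sigma(i)}-s_{i\tau(i)})\quad\text{is negligible under }\nu. \tag{17}$$

*Step 4. Returning to the i.i.d. system.* Apply (17) to two independent draws $\sigma,\sigma'$ for $A_4$, with the same $\tau$, and subtract. Then (17) holds for the pair $(\sigma,\sigma')$. Fix $\rho$, and let $A_4'$ be a random placement of four rows in $Q_\rho(c)$. By Lemma 10(c), the same holds for two independent draws for $A_4'$.

Choose $s$ to attain the maximum in $\Gamma_S$ for $A_4'$. Since $S^{-d}|U|$ is bounded in $L^2$, we obtain (11) for that system. By the lower bound in Lemma 10(a), (11) holds for the i.i.d. system on the event that $Q_\rho(c)$ contains at least four rows. The limiting probability of this event tends to one as $\rho\to\infty$. This proves (11), and hence (2).

*Step 5. Pairs of rows.* Let $n_{ij}^\sigma=\mathbf 1\{\sigma(i)=j\}$. With four independent draws,

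$$\sum_{i,i',j,j'}\operatorname{Cov}_q(n_{ij},n_{i'j'})^2=\frac14\,\mathbb E_q\langle n^\sigma-n^\tau,\ n^{\sigma'}-n^{\tau'}\rangle^2 .$$

By (2), this has expectation $o(N^2)$. By exchangeability, the $\ell^2$ distance between the law of $(\sigma(1),\sigma(2))$ and the product of its marginals tends to zero in probability. By Lemma 8, each marginal is carried, up to arbitrarily small mass, by the columns within distance $O(h)$ of $T(X_i)$. The number of these columns is tight, so the convergence holds in total variation. ∎

## 4. Clustering and the Limit Law

### 4.1 Distant moves do not interact

**Lemma 11.** *Let $W,W'$ be Hilbert space valued and conditionally i.i.d. given a $\sigma$-field $\mathcal G$, all depending on $N$. Suppose that $\|W\|$ is tight and $\langle W,W'\rangle\to0$ in probability. Then $\langle W,b\rangle\to0$ in probability for every $\mathcal G$-measurable $b$ with tight norm.*

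*Proof.* Put $W_t=W\mathbf 1\{\|W\|\le t\}$. The operator norm of $\mathbb E[W_t\otimes W_t\mid\mathcal G]$ is at most its Hilbert–Schmidt norm, which is $\mathbb E[\langle W_t,W_t'\rangle^2\mid\mathcal G]^{1/2}$. This tends to zero in probability. Let $t\to\infty$. ∎

**Proposition 12.** *Split the centers into two groups. Let $A,A'$ be placements of $p_1$ rows around the first group, and $E,E'$ placements of $p_2$ rows around the second, of arbitrary types. Then, uniformly over these placements,*

$$F(A,E)-F(A',E)-F(A,E')+F(A',E')\to0\quad\text{in probability}.$$

*Proof. Step 1. An i.i.d. background.* Let $b$ have tight norm, and let $z\sim P$ be independent of $b$ and of the background. We claim that

$$\langle\Phi(z)-\bar\Phi,b\rangle\to0\quad\text{in probability}. \tag{18}$$

We may assume $\|b\|\le1$. Draw $\tilde z$ from $P$ conditioned on $B=B_{Rh}(z)$, and put $W=\Phi(z)-\Phi(\tilde z)$. Let $(z',\tilde z',W')$ be a copy, conditionally independent given the background and $b$.

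The system with first rows $z,z'$ is i.i.d. Let $q$ be its Gibbs measure. Moving $z$ to $\tilde z$ changes $q$ by a density $g(\sigma(1))$, and moving $z'$ to $\tilde z'$ changes it by a density $g'(\sigma(2))$. By Lemma 7,

$$\mathbb E_q[gg']=\frac{Z(\tilde z,\tilde z')Z(z,z')}{Z(\tilde z,z')Z(z,\tilde z')}=e^{-\langle W,W'\rangle}.$$

The left side tends to one in probability, by Theorem 2 and Lemma 10(c). Lemma 11 gives $\langle W,b\rangle\to0$ in probability, and then in $L^1$ by (7). Averaging over $\tilde z$, we get $\mathbb E|\langle\Phi(z)-\bar\Phi_B,b\rangle|\to0$. Now let $R\to\infty$ and use the infrared bound (8). This proves (18).

*Step 2. Placements.* By telescoping, we may assume that $A'$ differs from $A$ by one move $x\to x'$, and $E'$ from $E$ by one move $z\to z'$. The quantity to be bounded is then

$$-\langle\Phi(x)-\Phi(x'),\ \Phi(z)-\Phi(z')\rangle ,$$

with the unmoved rows included in the background. By Lemma 10(b), its Lipschitz constant in all the positions, measured in units of $h$, is tight. It is therefore enough to prove convergence for independent uniform positions in the cubes. By Lemma 10(a), we may then take the background to be i.i.d. and independent of the centers. The points $z,z'$ have bounded densities, and are independent of the background and of $x,x'$. Apply (18) with $b=\Phi(x)-\Phi(x')$. ∎

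### 4.2 Proof of Theorem 3

We replace $k$ nearby rows by $k$ copies of one suitably averaged row. This does not affect the law of the long cycles. The $k$ copies are exchangeable, and we show that they sample the long cycles in proportion to their lengths.

Fix $k\ge2$ and $\eta\in(0,1)$. A power of two $R$ and an integer $L$ will be chosen large in terms of $k$ and $\eta$.

*Step 1. The modified system.* Let $c\sim P$ and $B=B_{Rh}(c)$. Let $\mathcal E$ be the event that $B$ contains between $NP(B)/2$ and $2NP(B)$ rows. For large $R$, we have $\mathbb P(\mathcal E^c)\le\eta$ and $NP(B)\ge4k$.

On $\mathcal E$, choose $k$ distinct rows of $B$ uniformly and relabel them $1,\dots,k$. The resulting law is at most $C_k$ times the *reference law*, under which these rows are i.i.d. from $P(\cdot\mid B)$ and the others are i.i.d. from $P$. The constant does not depend on $R$. Lemma 10 and Proposition 12 apply under the reference law.

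Draw $x_1,\dots,x_L$ independently from $P(\cdot\mid B)$. Draw also independent points $z_1,z_2,\dots$ from $P$, which we call *fresh* and treat as further centers. Define the row

$$u=\sum_{t=1}^L\frac{K(x_t,\cdot)}{Z(x_t,z_2,\dots,z_k)}. \tag{19}$$

Replace each of the rows $1,\dots,k$ by $u$. We mark the quantities of this system with a tilde. Its other $N-k$ rows remain exchangeable.

*Step 2. The cycle lengths are unaffected.* We claim that for every bounded function $H$ of $v^\downarrow$,

$$(\mathbb E_{\tilde q}H-\mathbb E_qH)\,\mathbf 1_{\mathcal E}\to0\quad\text{in probability}. \tag{20}$$

For $\mathbf t\in\{1,\dots,L\}^k$, move the chosen rows to $x_{t_1},\dots,x_{t_k}$, and let $g_{\mathbf t}$ be the density of the new Gibbs measure with respect to $q$. By multilinearity of the permanent, $\tilde q$ is a mixture of the measures $g_{\mathbf t}q$. So it suffices to show that $\mathbb E_q[WH]\to0$ for each of the finitely many functions

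$$W=\big(g_{\mathbf t}(\sigma)g_{\mathbf t'}(\tau)-1\big)\mathbf 1_{\mathcal E}\in L^2(q\otimes q).$$

Their norms are tight by Lemma 10(c). Repeat the choices of Step 1 independently on the same sample, obtaining $W'$ and densities $g'_{\mathbf t}$. When both choices succeed and the two cubes are distinct, the joint law is at most a constant times the reference law with two centers. Then $\log\mathbb E_q[g_{\mathbf t}g'_{\mathbf t}]$ is a mixed difference as in Proposition 12, so it tends to zero. Hence $\langle W,W'\rangle\to0$ in probability, and Lemma 11 gives (20).

*Step 3. Factorization.* Work under the reference law with $p=k+2$, so that $z=X_{k+1}$ and $z'=X_{k+2}$ are also fresh points. Write $\approx$ when the ratio of the two sides tends to one in probability as $N\to\infty$.

Divide the row of each fresh point $y$ by $Z(y,c,\dots,c)$, which changes no Gibbs measure. By Proposition 12, replacing one fresh point by another then changes $Z$ only up to $\approx$, provided neither appears elsewhere among the arguments. We may thus write $Z(A,*)$, where $*$ fills the remaining arguments with distinct unused fresh points. Put $w(z)=Z(z,z,*)/Z(*)$. Proposition 12 also gives

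$$Z(A,z,z,*)\approx w(z)\,Z(A,*)$$

for every list $A$ of points of $B$. By multilinearity and positivity, these relations remain valid when $A$ is $u^j$, meaning $j$ copies of $u$.

By Proposition 12 again, we may rescale $u$ so that the coefficient of $K(x_t,\cdot)$ in (19) is $\approx Z(*)/(LZ(x_t,*))$. Define

$$\zeta_j=\frac{Z(u^j,*)}{Z(*)},\qquad\gamma=\frac{\zeta_{k+1}\zeta_{k-1}}{\zeta_k^2}.$$

Then $\zeta_0\approx\zeta_1\approx1$. Formula (5) gives

$$2\tilde\Pi_{1,k+1}\approx\gamma w(z),\qquad2\tilde\Pi_{1,k+2}\approx\gamma w(z'),\qquad2\tilde\Pi_{k+1,k+2}\approx w(z)w(z').$$

Therefore

$$2\,\tilde\Pi_{1,k+1}\tilde\Pi_{1,k+2}\approx\gamma^2\,\tilde\Pi_{k+1,k+2}. \tag{21}$$

Apply (6) with background $(u^{j-1},*)$, taking for $u'$ the average of $n$ further fresh rows. Dropping the diagonal terms of $Z(u',u')$ gives $\zeta_j^2\ge(1-1/n-o_p(1))\zeta_{j-1}\zeta_{j+1}$ for $1\le j\le k$. Since $n$ is arbitrary and $\zeta_0\approx\zeta_1\approx1$, induction gives $\zeta_{j+1}\le(1+o_p(1))\zeta_j$. It follows that

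$$\gamma\ge(1-o_p(1))\,\zeta_{k+1}^2. \tag{22}$$

*Step 4. A lower bound on $\zeta_{k+1}$.* Put $n=k+1$, and return $z'$ to the bulk, so that $F$ has $n$ arguments. For distinct $t_1,\dots,t_n\le L$ and $I\subset\{1,\dots,n\}$, let $F_I$ be the value of $F$ whose $a$-th argument is $x_{t_a}$ for $a\in I$ and $z_{t_a}$ otherwise. Put

$$\Xi_{\mathbf t}=F_{\{1,\dots,n\}}-F_\emptyset-\sum_{a=1}^n(F_{\{a\}}-F_\emptyset),$$

and let $\bar\Xi$ be its average over $\mathbf t$. Expand $Z(u^n,*)$, keep the terms with distinct indices, and apply Jensen's inequality. This gives

$$\zeta_n\ge(1-n^2/L-o_p(1))\,e^{\bar\Xi}. \tag{23}$$

Telescoping twice and using Lemma 7,

$$\Xi_{\mathbf t}=-\sum_{a<b}\langle W_{t_a},W_{t_b}\rangle,\qquad W_t=\Phi(x_t)-\Phi(z_t).$$

In the term $(a,b)$, the background of $\Phi$ consists of the bulk, the points $x_{t_j}$ with $j<a$, and the points $z_{t_j}$ with $j>a$, $j\ne b$.

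Fix these background indices. The average of $\langle W_t,W_{t'}\rangle$ over distinct remaining indices is at most $2\|\bar W\|^2$, where $\bar W$ is the mean of the $W_t$ over the $L-n+2$ remaining indices. If the background were i.i.d. and independent of $B$, Proposition 9 would give

$$\mathbb E\|\bar W\|^2\le C(R^{1-d/2}+1/L).$$

The actual background has at most $k$ rows sampled inside $B$. On $\mathcal E$ it has at most $3NP(B)$ rows in $B$. On that event, the density of its unlabeled law with respect to the i.i.d. law is at most $C_k$. Hence

$$\mathbb E\big[\max(-\bar\Xi,0);\ \mathcal E\big]\le C_k(R^{1-d/2}+1/L).$$

By (22) and (23), we may choose $R$ and $L$ so that

$$\limsup_{N\to\infty}\ \mathbb P(\mathcal E,\ \gamma^2<1-\eta)\le\eta. \tag{24}$$

*Step 5. Conclusion.* Let $\chi$ list the fractions of the rows $1,\dots,k$ on each cycle of the modified system. These rows are identical, so (10) holds. Put $\psi=\mathbb E_{\tilde q}\langle\chi,v\rangle=N^{-1}\sum_j\tilde\Pi_{1j}$. Then

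$$\tilde m_N^2-4\psi^2=\frac2{N^2}\sum_{i,j}\big(\tilde\Pi_{ij}-2\tilde\Pi_{1i}\tilde\Pi_{1j}\big).$$

By (21), (24) and exchangeability, the positive part of this quantity has expectation at most $C\eta+o(1)$ on $\mathcal E$, with $C$ an absolute constant. By (10) and $\tilde m_N^2\le2$,

$$\mathbb E_{\tilde q}\|v-\tilde m_N\chi\|_2^2=\tilde m_N(\tilde m_N-2\psi)+\frac{\tilde m_N^2}{2k}\le(\tilde m_N^2-4\psi^2)_++\frac1k .$$

Let $H$ be 1-Lipschitz on $\ell^2$. Apply (20) to $H$ and to $\|v\|_2^2$; the latter gives $\tilde m_N-m_N\to0$ on $\mathcal E$. Decreasing rearrangement is a contraction in $\ell^2$, so

$$\limsup_{N\to\infty}\ \mathbb E\,\Big|\mathbb E_qH(v^\downarrow)-\mathbb E\big[H(m_NV_k)\mid X,Y\big]\Big|\le C\sqrt{\eta+1/k}.$$

Let $\eta\to0$ and $k\to\infty$. The nonnegative decreasing sequences with sum at most $\sqrt2$ form a compact subset of $\ell^2$. The convergence is therefore uniform over 1-Lipschitz $H$, which proves (3).

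Finally, $1/m_N$ is tight by Theorem 1, since $m_N^2\le2$. The remaining assertions follow from (3), because the first coordinate of $V$ is almost surely positive. ∎

## References

[1] M. Ajtai, J. Komlós and G. Tusnády. On optimal matchings. *Combinatorica* 4 (1984).

[2] R. Arratia, A. D. Barbour and S. Tavaré. *Logarithmic Combinatorial Structures: A Probabilistic Approach*. EMS, 2003.

[3] V. Betz and D. Ueltschi. Spatial random permutations and Poisson–Dirichlet law of cycle lengths. *Electron. J. Probab.* 16 (2011).

[4] S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro. Scaling hypothesis for the Euclidean bipartite matching problem. *Phys. Rev. E* 90 (2014).

[5] N. Chandgotia, S. Sheffield and C. Wolfram. Large deviations for the 3D dimer model. arXiv:2304.08468.

[6] E. del Barrio, A. González-Sanz, J.-M. Loubes and D. Rodríguez-Vítores. Distributional limit theory for optimal transport. arXiv:2505.19104.

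[7] D. Elboim and R. Peled. Limit distributions for Euclidean random permutations. *Comm. Math. Phys.* 369 (2019).

[8] D. Elboim and A. Sly. Infinite cycles in the interchange process in five dimensions. arXiv:2211.17023.

[9] J. Faraut and K. Harzallah. Distances hilbertiennes invariantes sur un espace homogène. *Ann. Inst. Fourier* 24 (1974).

[10] S. Feng and G. Mordant. Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597. For dimensions five and higher, S. Feng, arXiv:2610.14304.

[11] R. P. Feynman. Atomic theory of the λ transition in helium. *Phys. Rev.* 91 (1953).

[12] J. Fröhlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50 (1976).

[13] D. Gandolfo, J. Ruiz and D. Ueltschi. On a model of random cycles. *J. Stat. Phys.* 129 (2007).

[14] A. Gladkich and R. Peled. On the cycle structure of Mallows permutations. *Ann. Probab.* 46 (2018).

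[15] A. González-Sanz, J.-M. Loubes and J. Niles-Weed. Weak limits of entropy regularized optimal transport; potentials, plans and divergences. arXiv:2207.07427.

[16] S. Grosskinsky, A. A. Lovisolo and D. Ueltschi. Lattice permutations and Poisson–Dirichlet distribution of cycle lengths. *J. Stat. Phys.* 146 (2012).

[17] Z. Harchaoui, L. Liu and S. Pal. Asymptotics of discrete Schrödinger bridges via chaos decomposition. *Bernoulli* 30 (2024). arXiv:2011.08963.

[18] O. J. Heilmann and E. H. Lieb. Theory of monomer-dimer systems. *Comm. Math. Phys.* 25 (1972).

[19] A. Klippel, L. Taggi and W. Wu. Dimer model and random lattice permutations with general weights. arXiv:2609.29671.

[20] J. H. van Lint. Notes on Egoritsjev's proof of the van der Waerden conjecture. *Linear Algebra Appl.* 39 (1981).

[21] M. Mézard and G. Parisi. The Euclidean matching problem. *J. Physique* 49 (1988).

[22] Y. Peres and A. Sly. Rigidity and tolerance for perturbed lattices. arXiv:1409.4490.

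[23] A. Quitmann and L. Taggi. Macroscopic loops in the 3d double-dimer model. arXiv:2206.08284.

[24] O. Schramm. Compositions of random transpositions. *Israel J. Math.* 147 (2005).

[25] S. Sheffield. Random surfaces. *Astérisque* 304 (2005).

[26] L. Taggi. Uniformly positive correlations in the dimer model and macroscopic interacting self-avoiding walk in $\mathbb Z^d$, $d\ge3$. *Comm. Pure Appl. Math.* 75 (2022).

[27] R. Tripathi. On the partition function of a class of Mallows model. arXiv:2605.03647.
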